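\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Tr}{Tr}
\def\QQ{\mathbb Q}\def\CC{\mathbb C}\def\FF{\mathbb F}\def\PP{\mathbb P}
\def\cC{\mathcal C}\def\cG{\mathcal G}\def\cO{\mathcal O}
\def\cP{\mathcal P}\def\cX{\mathcal X}
\newcommand{\Kb}{\overline{K}}
\newcommand{\tr}{\mathrm{tr}}

\title[Weight--monodromy for threefolds]{Weight--monodromy for threefolds swept out by surfaces not of general type}
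\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Deligne's $\ell$-adic weight--monodromy conjecture for every smooth projective threefold over a $p$-adic field that is swept out by surfaces not of general type. This includes all threefolds of Kodaira dimension one or two and all Calabi--Yau threefolds with a genus one, K3 or abelian fibration, with no condition on $p$ or on the reduction. We reduce to the fibre product of an elliptic surface and an arbitrary fibred surface, and construct a semistable model of it. The transcendental classes of degree two on the components of its special fibre come from surfaces and from abelian varieties, and we control their intersection form using the positivity of the Rosati involution. We deduce that the local $L$-factors and conductors of these threefolds are independent of $\ell$.
\end{abstract}

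\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective geometrically connected variety over a finite extension $K$ of $\QQ_p$ and let $\ell\neq p$ be a prime. The Galois representation $V=H^w(X_{\Kb},\QQ_\ell)$ carries a nilpotent monodromy operator $N$. The eigenvalues of a lift of the geometric Frobenius are Weil numbers, and grouping them by weight gives a grading $V=\bigoplus_j V_j$ with $N(V_j)\subset V_{j-2}$. We say that $V$ is \emph{pure} of weight $w$ if
\[ N^a\colon V_{w+a}\longrightarrow V_{w-a} \]
is an isomorphism for all $a\geq 0$. Deligne's weight--monodromy conjecture \cite{HodgeI} predicts that this always holds. It implies that $N$ is determined by the semisimplification of $V$ up to isomorphism and Frobenius semisimplification, and it bounds the poles of the local $L$-factors at places of bad reduction.

\subsection{The conjecture in dimension three}

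In equal characteristic, the conjecture is a theorem of Deligne \cite{WeilII} and Ito \cite{ItoEq}. Over $p$-adic fields, it holds for $w\leq 2$ by the work of Grothendieck and of Rapoport and Zink \cite{RZ}, combined with de Jong's alterations \cite{dJ}. The first open case is therefore the middle cohomology of a threefold.

For a threefold with strictly semistable reduction, the difficulty lies in the restriction map from $H^2$ of the components of the special fibre to $H^2$ of their pairwise intersections. One has to control the intersection form on the image of this map. For divisor classes, this is done by the Hodge index theorem, and in this way Ito \cite{Ito3} proved the conjecture for threefolds with a projective strictly semistable model on whose components $H^2$ is spanned by divisors. In this paper, we control the remaining transcendental classes for a family of threefolds which is defined in terms of the birational geometry of $X_{\Kb}$ alone.

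\subsection{Results and methods}

We say that a threefold $X$ is \emph{swept out by surfaces not of general type} if there are a smooth projective threefold $X'$ over $\Kb$, a dominant rational map $X'\dashrightarrow X_{\Kb}$ and a morphism from $X'$ onto a curve whose geometric generic fibre is a connected surface not of general type.

\begin{thm}[Weight--monodromy]\label{main thm}
Let $X$ be a smooth projective geometrically connected threefold over a finite extension $K$ of $\QQ_p$. If $X$ is swept out by surfaces not of general type, then $H^w(X_{\Kb},\QQ_\ell)$ is pure of weight $w$ for all $w$ and all $\ell\neq p$.
\end{thm}

By a \emph{Calabi--Yau threefold}, we mean a projective threefold with terminal singularities and numerically trivial canonical class, such that all its finite covers which are \'etale in codimension one have irregularity zero. The classification of threefolds then gives the following statement.

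\begin{cor}\label{cor classification}
The weight--monodromy conjecture holds for every smooth projective geometrically connected threefold $X$ over $K$ such that $X_{\Kb}$ is neither of general type nor birational to a Calabi--Yau threefold. It also holds if $X_{\Kb}$ is birational to a Calabi--Yau threefold which admits a morphism onto a curve or a surface.
\end{cor}

Together with results of T.~Saito \cite{TSaito} and Tankeev \cite{Tankeev}, we obtain independence of $\ell$.

\begin{cor}\label{cor independence}
For $X$ as in Theorem \ref{main thm} or Corollary \ref{cor classification}, the Frobenius semisimplification of the Weil--Deligne representation of $H^w(X_{\Kb},\QQ_\ell)$ is independent of $\ell\neq p$. In particular, so are its $L$-factor and its conductor.
\end{cor}

The main case of Theorem \ref{main thm} is the following one.

\begin{thm}\label{thm fibre product}
Let $F$ be the function field of a geometrically connected curve over $K$. Let $\Gamma_1$ be an elliptic curve and $\Gamma_2$ be a smooth projective geometrically connected curve of genus at least two over $F$. If $X$ is a smooth projective threefold over $K$ with function field $F(\Gamma_1\times_F\Gamma_2)$, then $H^3(X_{\Kb},\QQ_\ell)$ is pure of weight three.
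\end{thm}

Since elliptic curves have only one modulus, every threefold with a genus one fibration is dominated by such a fibre product. K3 fibrations reduce to this case because K3 surfaces are covered by curves of genus one, and fibrations in abelian surfaces reduce to K3 fibrations by the Kummer construction (see \S\ref{sec proofs}).

To prove Theorem \ref{thm fibre product}, we first separate the algebraic and transcendental parts of the weight spectral sequence, which leads to a non-degeneracy criterion (Proposition \ref{prop criterion}). An arbitrary semistable alteration of $X$ has components about which nothing is known, so in \S\ref{sec model} we construct a model whose components are again birational to fibre products. In \S\ref{sec transcendental}, we use the theorems of Tate and Zarhin on homomorphisms of abelian varieties to show that the transcendental classes on these components are spanned by pullbacks from surfaces and by products of classes of degree one. For the pullbacks, the criterion comes down to a positive definite form on the edges of a graph. For the products, it becomes a statement about an algebra of endomorphisms of an abelian variety, and follows from Weil's positivity theorem.

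\subsection{Related works and further directions}

The closest earlier result is that of Ito \cite{Ito3}, and Proposition \ref{prop criterion} reduces to his theorem when there are no transcendental classes. The principle that positivity implies purity goes back to Rapoport and Zink \cite{RZ} and was developed by M.~Saito \cite{MSaitoPos}. Our resolution of the fibre product follows the procedure used by Gross and Schoen \cite{GS} for products of semistable curves.

In arbitrary dimension, the conjecture was proved for $p$-adically uniformised varieties by Ito \cite{ItoUnif}, and for set-theoretic complete intersections in toric varieties by Scholze \cite{Scholze}. Scholze's theorem applies to many fibred Calabi--Yau threefolds, but it depends on their equations. To our knowledge, the conjecture was not known for all elliptic threefolds or for all K3 fibrations.

We do not prove the conjecture for all threefolds: our argument does not treat threefolds of general type or arbitrary Calabi--Yau threefolds. We also do not treat the case $\ell=p$. The assumption that $\Gamma_1$ has genus one is only needed for Lemma \ref{lemma invariants}. For two curves of higher genus there can be further monodromy invariant classes, and extending Theorem \ref{thm fibre product} would require a positivity statement for them.

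\subsection*{Set-up}

Purity is preserved by direct sums, direct summands and tensor products, and can be checked after a finite extension of $K$. In particular, it makes sense for varieties over $\Kb$, and we enlarge $K$ whenever it is convenient. By the results recalled above and Poincar\'e duality, the conjecture for a threefold is equivalent to the purity of $H^3$.

Let $k$ be an algebraic closure of the residue field of $K$. For a variety $Z$ over $k$ or $\Kb$, we write $H^i(Z):=H^i(Z,\QQ_\ell)$; we trivialise $\QQ_\ell(1)$ and omit Tate twists. Any finite collection of varieties and morphisms over $k$ descends to a finite field $\FF_q$, and weights and Frobenius eigenvalues refer to such a descent.

\medskip

\noindent\textbf{Notation.} For a smooth projective variety $Z$ over $k$, we let $\NS(Z)\subset H^2(Z)$ be the $\QQ_\ell$-span of the divisor classes and we let
\[ T(Z):=\{x\in H^2(Z) : x \text{ has degree zero on every curve in } Z\}. \]
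Both subspaces are preserved by pullbacks. Numerically trivial divisors are homologically trivial, so $\NS(Z)\cap T(Z)=0$. If $Z$ is a curve, then $T(Z)=0$. If $Z$ is a surface, then $H^2(Z)$ is the orthogonal direct sum of $\NS(Z)$ and $T(Z)$. We call a subspace \emph{non-degenerate} if the ambient bilinear form restricts to a non-degenerate form on it.

\section{A criterion for semistable threefolds}\label{sec criterion}

In this section, $\cX$ is a projective strictly semistable scheme of relative dimension three over $\cO_K$, with generic fibre $X$ and ample line bundle $L$. We order the irreducible components $Y_i$ of $Y:=\cX_k$ and let $Y^{(m)}$ be the disjoint union of their $(m+1)$-fold intersections, which is smooth and projective of dimension $3-m$. The connected components of the $Y^{(m)}$ are called \emph{strata}.

\subsection{The weight spectral sequence}

Rapoport and Zink \cite{RZ} (see also \cite[\S 2]{TSaito}) construct a spectral sequence
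\[ E_1^{a,b}=\bigoplus_{i\geq\max(0,-a)}H^{b-2i}(Y^{(a+2i)})\ \Longrightarrow\ H^{a+b}(X_{\Kb}). \]
It degenerates at $E_2$, and $E_2^{a,b}$ is the part of weight $b$ of $H^{a+b}(X_{\Kb})$. Up to signs, $d_1$ is the sum of the alternating restriction maps $\rho\colon H^*(Y^{(m)})\to H^*(Y^{(m+1)})$ and of their Poincar\'e duals $\gamma$. The operator $N$ is induced by maps $E_1^{a,b}\to E_1^{a+2,b-2}$ which are, up to sign, the identity on the summands common to both sides.

For a stratum $Z$, let $A^*(Z)\subset H^{2*}(Z)$ be the $\QQ$-algebra of algebraic classes. These algebras form a subcomplex $A_1\subset E_1$ stable under $N$, whose cohomology we denote by $A_2$. The theorem on the cohomology of polarised bigraded Lefschetz modules \cite[Proposition 4.2.2]{MSaito}, \cite[Th\'eor\`eme 4.5]{GN} has the following consequence, in which form it is used in \cite{BGS,ItoUnif}.

\begin{thm}\label{thm Lefschetz modules}
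Suppose that for every stratum $Z$, the algebra $A^*(Z)$ is finite-dimensional and satisfies hard Lefschetz and the Hodge--Riemann relations with respect to $L$. Then $N^a\colon A_2^{-a,w+a}\to A_2^{a,w-a}$ is an isomorphism for all $a\geq 0$ and all $w$.
\end{thm}

\subsection{Separating the transcendental classes}

\begin{prop}\label{prop criterion}
Assume that
\begin{enumerate}[label=\emph{(\roman*)}]
\item $H^2(Y_i)=\NS(Y_i)\oplus T(Y_i)$ for every $i$, and
\item the subspace $\rho(T(Y^{(0)}))$ of $H^2(Y^{(1)})$ is non-degenerate.
\end{enumerate}
Then $H^3(X_{\Kb})$ is pure of weight three.
\end{prop}

\begin{proof}
We have to show that $N^a\colon E_2^{-a,3+a}\to E_2^{a,3-a}$ is an isomorphism for $a=1,2,3$.

For $a=2,3$, let $I$ be the image of $\rho\colon H^{3-a}(Y^{(a-1)})\to H^{3-a}(Y^{(a)})$. Then $N^a$ is, up to sign, the natural map $I^\perp\to H^{3-a}(Y^{(a)})/I$, so we need $I$ to be non-degenerate. For $a=3$, it is spanned by a rational subspace of a positive definite rational quadratic space. For $a=2$, it is the rational Tate module of an abelian subvariety of $\Pic^0(Y^{(2)})$, and a polarisation restricts to a polarisation on this subvariety.

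We now consider $a=1$. By (i), the $\QQ_\ell$-span $T(Y_i)^\perp\subset H^4(Y_i)$ of the curve classes has the same dimension as $\NS(Y_i)$. By the Hodge index theorem, the form $(D,D')\mapsto L\cdot D\cdot D'$ on $A^1(Y_i)$ is non-degenerate. Hence every curve class can be written as $L\cdot D$ with $D\in\NS(Y_i)$, and $D$ lies in $A^1(Y_i)$ because curves have rational intersection numbers with divisors. Thus $A^2(Y_i)=L\cdot A^1(Y_i)$. Using the Hodge index theorem again, we see that every stratum $Z$ satisfies the assumptions of Theorem \ref{thm Lefschetz modules}, and that $A^*(Z)\otimes\QQ_\ell$ embeds in $H^{2*}(Z)$ as a non-degenerate subspace.

The maps $\rho$ and $\gamma$ preserve algebraic classes and are dual to each other, so they also preserve the orthogonal complements of the algebraic classes. Therefore the even rows of $E_1$ split, compatibly with $d_1$ and $N$, as the sum of $A_1\otimes\QQ_\ell$ and a complement. Theorem \ref{thm Lefschetz modules} applies to the first summand. The complement consists of
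\[ T(Y^{(0)})\xrightarrow{\ \rho\ }T(Y^{(1)}) \]
in the columns $0,1$ of the row $b=2$, and of the dual complex in the columns $-1,0$ of the row $b=4$. If $I:=\rho(T(Y^{(0)}))$ and $I^\perp$ is its orthogonal in $T(Y^{(1)})$, then on this summand $N\colon E_2^{-1,4}\to E_2^{1,2}$ is, up to sign, the natural map $I^\perp\to T(Y^{(1)})/I$. It is an isomorphism by (ii).
\end{proof}

\section{Semistable models of fibre products}\label{sec model}

In this section and the next, $F$, $\Gamma_1$ and $\Gamma_2$ are as in Theorem \ref{thm fibre product}. We allow finite extensions of $F$, which is harmless by Lemma \ref{lemma dominant} below. In particular, we assume that the $\ell^2$-torsion points of $\Gamma_1$ are defined over $F$.

\subsection{Models of the two curves}\label{sec curves}

Following \cite[2.22]{dJ}, a semistable curve over a scheme is \emph{split} if in each fibre the irreducible components are smooth and geometrically irreducible and the nodes are rational. This property is stable under base change.

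\begin{prop}\label{prop curves}
After finite extensions of $K$ and $F$, there are
\begin{enumerate}[label=\emph{(\roman*)}]
\item a projective strictly semistable curve $\cC$ over $\cO_K$ with function field $F$, together with a strict normal crossings divisor $\Delta\subset\cC$ containing the special fibre, and
\item projective split semistable curves $f_m\colon\cG_m\to\cC$ with generic fibres $\Gamma_m$ for $m=1,2$, such that $f_m$ is smooth over $\cC\setminus\Delta$ and $\cG_m$ is regular.
\end{enumerate}
\end{prop}

\begin{proof}
By the properness of the moduli stacks of stable pointed curves, $(\Gamma_1,0)$ and $\Gamma_2$ extend to stable curves over an alteration of a projective model of $F$. By \cite[Theorem 5.8]{dJ}, whose proof changes the generic fibre only by extension of scalars, both curves acquire projective split semistable models after a further alteration of the base. We then apply \cite[Theorem 6.5]{dJ} to the base and to the union of its special fibre with the two discriminants, which gives $(\cC,\Delta)$. Finally, by \cite[Proposition 3.6]{dJ}, a split semistable curve over $\cC$ which is smooth outside $\Delta$ has a projective modification which is regular and has the same properties.
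\end{proof}

After an unramified extension of $K$, we can assume that the components of all special fibres are geometrically irreducible. At a point where $f_m$ is not smooth, $\cG_m$ has a formal local equation $xy=h$ over $\cC$, where $h$ is a monomial in the local equations of the components of $\Delta$. As $\cG_m$ is regular, this equation is
\begin{equation}\label{eq node}
xy=s,
\end{equation}
where $s$ defines a single component of $\Delta$. The branches $x=0$ and $y=0$ meet above the generic point of this component. Since $f_m$ is split, they therefore belong to different irreducible components of $f_m^{-1}(\Delta)$. We deduce the following properties.
\begin{enumerate}[label=(\alph*)]
\item The scheme $\cG_m$ is strictly semistable over $\cO_K$. Each component $Z$ of $\cG_{m,k}$ is a smooth projective surface, fibred over a component $B$ of $\cC_k$ with smooth geometrically connected generic fibre.
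\item If $Z\neq Z'$ are components of $\cG_{m,k}$, then $Z\cap Z'$ is a disjoint union of smooth curves. If $Z$ and $Z'$ lie over the same component $B$, then each of these curves is the image of a section over $B$.
\end{enumerate}
For the last claim, note that such a curve is \'etale over $B$ by \eqref{eq node}, and has degree one over $B$ because the nodes are rational.

\subsection{A small resolution}

\begin{prop}\label{prop model}
There is a projective strictly semistable scheme $\cX$ over $\cO_K$ with a birational morphism $(p_1,p_2)\colon\cX\to\cP:=\cG_1\times_\cC\cG_2$ such that the following statements hold.
\begin{enumerate}[label=\emph{(\roman*)}]
\item The components $Y_i$ of $\cX_k$ are in bijection with the pairs $(Z_{1,i},Z_{2,i})$ of components of $\cG_{1,k}$ and $\cG_{2,k}$ lying over a common component $B_i$ of $\cC_k$.
\item The morphism $Y_i\to Z_{1,i}\times_{B_i}Z_{2,i}$ is an isomorphism over the complement of a closed subset of dimension at most one.
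\end{enumerate}
\end{prop}

\begin{proof}
Consider a closed point $(P_1,P_2)$ of $\cP$. If one of the $f_m$ is smooth at $P_m$, then $\cP$ is smooth over the other factor at this point. Otherwise, there are regular parameters $s,t$ on $\cC$, which include the local equations of $\Delta$, such that $\cP$ has one of the two local forms
\[ x_1y_1=s,\quad x_2y_2=t \qquad\text{or}\qquad x_1y_1=x_2y_2=s. \]
The first is regular with parameters $x_1,y_1,x_2,y_2$. The second is singular along the one-dimensional locus $x_1=y_1=x_2=y_2=0$.

For each pair of components $Z_m\subset f_m^{-1}(\Delta)$ lying over the same component of $\Delta$, the fibre product $Z_1\times_\cC Z_2$ is a prime Weil divisor on $\cP$. We order these divisors and let $\cX$ be the result of successively blowing up their birational transforms. Such a blow-up has no effect where the divisor is Cartier, and in particular on the regular locus. At a singular point, the first blow-up to have an effect is, up to symmetry, that of the ideal $(x_1,x_2)$. On the chart $x_1=ux_2$, we obtain $y_2=uy_1$ and the single equation
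\[ ux_2y_1=s, \]
and the other chart is similar. These charts are regular, so the later blow-ups do not change them.

Hence $\cX$ is regular, and $\cX\to\cP$ is an isomorphism over the regular locus and contracts no divisor. A uniformiser of $\cO_K$ is locally a product of distinct regular parameters on $\cC$, and the above equations show that the same is true on $\cX$. They also show that distinct local branches of $\cX_k$ lie over distinct pairs of local branches of $\cG_{1,k}$ and $\cG_{2,k}$. By (a), these branches belong to distinct components of $\cX_k$. Thus $\cX$ is strictly semistable, and (i) and (ii) follow from the construction.
\end{proof}

\section{Transcendental classes on the special fibre}\label{sec transcendental}

In this section, we verify the two assumptions of Proposition \ref{prop criterion} for the model $\cX$ of Proposition \ref{prop model}. All varieties are over $k$.

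For smooth projective varieties $Z$ and $Z'$, Frobenius acts semisimply on $V=H^1(Z)\otimes H^1(Z')$. We let $V^{\tr}\subset V$ be the direct summand corresponding to the eigenvalues $\lambda$ for which $\lambda/q$ is not a root of unity, and we use the same notation for finite direct sums of such spaces. Since every curve is defined over a finite field, $V^{\tr}$ is contained in $T(Z\times Z')$. By Tate's theorem \cite{Tate}, the complementary summand is contained in $\NS(Z\times Z')$.

\subsection{The cohomology of a component}

We fix a component $Y_i$ and write $Z_m:=Z_{m,i}$ and $B:=B_i$. Let
\[ c_i\colon V_i:=H^1(Z_1)\otimes H^1(Z_2)\longrightarrow H^2(Y_i),\qquad \alpha\otimes\beta\mapsto p_1^*\alpha\cup p_2^*\beta. \]
We choose a dense affine open $U\subset B$ over which both $Z_m$ are smooth, and let $\mathcal V_m$ be the local system on $U$ given by $H^1$ of the fibres of $Z_m$.

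\begin{prop}\label{prop component}
We have $H^2(Y_i)=\NS(Y_i)\oplus T(Y_i)$ and
\[ T(Y_i)=p_1^*T(Z_1)+p_2^*T(Z_2)+c_i(V_i^{\tr}). \]
\end{prop}

\begin{proof}
The right side is contained in $T(Y_i)$, and $\NS(Y_i)\cap T(Y_i)=0$. In view of the decompositions of $H^2(Z_m)$ and of $V_i$, it is enough to prove that
\begin{equation}\label{eq span}
H^2(Y_i)=\NS(Y_i)+p_1^*H^2(Z_1)+p_2^*H^2(Z_2)+c_i(V_i).
\end{equation}

Let $P_U:=Z_{1,U}\times_U Z_{2,U}$, which is a smooth threefold. Removing a closed subset of dimension at most one from $P_U$ does not change $H^2$. By Proposition \ref{prop model} (ii), we thus have a restriction map $H^2(Y_i)\to H^2(P_U)$, whose kernel is spanned by divisor classes. As $U$ is an affine curve, the Leray spectral sequence gives an exact sequence
\[ 0\to H^1(U,\mathcal V_1)\oplus H^1(U,\mathcal V_2)\to H^2(P_U)\to \QQ_\ell^{\oplus 2}\oplus H^0(U,\mathcal V_1\otimes\mathcal V_2)\to 0, \]
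in which $\QQ_\ell^{\oplus 2}$ is spanned by the pullbacks of ample classes on $Z_1$ and $Z_2$.

Let $y\in H^2(Y_i)$. By Lemma \ref{lemma invariants} below, after subtracting an element of $\NS(Y_i)+c_i(V_i)$, we can assume that $y$ restricts to an element $(y_1,y_2)$ of the left term. Since $H^2(Y_i)$ has weight two, $y_m$ lies in the part of weight two of $H^1(U,\mathcal V_m)\subset H^2(Z_{m,U})$. The cokernel of $H^2(Z_m)\to H^2(Z_{m,U})$ embeds in the Poincar\'e dual of $H^1(Z_m\setminus Z_{m,U})$, and so has weights at least three. Hence $y_m$ extends to a class $\tilde y_m\in H^2(Z_m)$. Then $y-p_1^*\tilde y_1-p_2^*\tilde y_2$ vanishes on $P_U$ and so lies in $\NS(Y_i)$, which proves \eqref{eq span}.
\end{proof}

It remains to describe the monodromy invariant classes.

\begin{lemma}\label{lemma invariants}
The space $H^0(U,\mathcal V_1\otimes\mathcal V_2)$ is spanned by the image of $c_i(V_i)$ and by the K\"unneth components of divisor classes on $P_U$.
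\end{lemma}

\begin{proof}
The generic fibre of $Z_1\to B$ is a component of a semistable curve of arithmetic genus one. If it has genus zero, then $\mathcal V_1=0$. Otherwise, $\Gamma_1$ has good reduction at the generic point of $B$, and its reduction $E$ is the Jacobian of this fibre. In particular, the $\ell^2$-torsion points of $E$ are defined over $k(B)$.

Suppose that $j(E)\in k$. Elliptic curves with full level $\ell^2$ structure have a fine moduli space, so $E$ and $\mathcal V_1$ are constant. Therefore
\[ H^0(U,\mathcal V_1\otimes\mathcal V_2)=H^0(U,\mathcal V_1)\otimes H^0(U,\mathcal V_2). \]
The map $H^1(Z_{m,U})\to H^0(U,\mathcal V_m)$ is surjective and its target has weight one, whereas the cokernel of $H^1(Z_m)\to H^1(Z_{m,U})$ has weight two. Hence $H^1(Z_m)$ surjects onto $H^0(U,\mathcal V_m)$, and all invariant classes come from $c_i(V_i)$.

Now suppose that $j(E)\notin k$. By Poincar\'e duality on the fibres, the space in question is $M:=\Hom(\mathcal V_1,\mathcal V_2)$. By Igusa's theorem \cite{Igusa}, $\mathcal V_1$ is absolutely irreducible, so the evaluation map $\mathcal V_1\otimes M\to\mathcal V_2$ is injective. There are only finitely many supersingular $j$-invariants, so after enlarging $\FF_q$ we can choose a point $x\in U(\FF_q)$ at which $E$ has ordinary reduction. The Frobenius eigenvalues $a$ and $q/a$ on $\mathcal V_{1,x}$ generate the unit ideal in the ring of algebraic integers, as their product is $q$ and their sum is an integer prime to $p$.

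Let $\mu$ be an eigenvalue of Frobenius on $M$. Then $a\mu$ and $(q/a)\mu$ are eigenvalues on $\mathcal V_{2,x}$, so they are algebraic integers whose complex absolute values all equal $q^{1/2}$. It follows that $\mu$ is an algebraic integer whose absolute values all equal one, and thus is a root of unity. Moreover, Frobenius acts semisimply on $M\subset\Hom(\mathcal V_{1,x},\mathcal V_{2,x})$. After enlarging $\FF_q$ again, it therefore acts trivially, which means that the elements of $M$ commute with the absolute Galois group of the global field $\FF_q(B)$.

By the theorem of Zarhin and Mori (\cite{Zarhin}, and \cite[Chapitre XII]{MB} for arbitrary $p$), Galois equivariant maps between the rational Tate modules of abelian varieties over this field are $\QQ_\ell$-linear combinations of homomorphisms. Homomorphisms between the Jacobians of two curves are induced by $\QQ$-divisors on the product of the curves, and taking closures in $P_U$ gives the required divisor classes.
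\end{proof}

\subsection{Positivity for products of classes of degree one}

\begin{defn}
A linear map $H^1(Z)\to H^1(Z')$ is \emph{algebraic} if it is a rational multiple of a map induced by a homomorphism of Picard varieties. A linear map between finite direct sums of spaces of the form $H^1(Z)\otimes H^1(Z')$ is \emph{decomposable} if each of its components is a finite sum of tensor products of algebraic maps.
\end{defn}

For example, pullbacks are algebraic. Decomposable maps are stable under composition and commute with a power of Frobenius.

\begin{prop}\label{prop positivity}
Let $V$ be a finite direct sum of spaces of the form $H^1(Z)\otimes H^1(Z')$. For each $e$ in a finite set, let $h_e\colon S_e\to D_e$ be a morphism from a connected smooth projective surface to a smooth projective curve, and let $v_e$ be a decomposable map from $V$ to either $H^1(S_e)\otimes H^1(D_e)$ or $H^1(D_e)\otimes H^1(S_e)$. Let $\theta_e\colon V\to H^2(S_e)$ be obtained from $v_e$ by applying $h_e^*$ and the cup product, and write $\theta:=(\theta_e)_e$. Then $\theta(V^{\tr})$ is a non-degenerate subspace of $\bigoplus_e T(S_e)$.
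\end{prop}

\begin{proof}
The inclusion $\theta_e(V^{\tr})\subset T(S_e)$ follows from the compatibility with Frobenius. If $h_e$ is constant, then $\theta_e=0$ and we discard $e$. By Stein factorisation, we can then assume that $h_{e*}\cO_{S_e}=\cO_{D_e}$. We write the argument for maps $v_e$ with target $H^1(S_e)\otimes H^1(D_e)$. For the other indices $e$, one reverses the order of the factors in what follows, which does not change the sign in \eqref{eq form}.

Let $\Phi_e$ be a fibre of $h_e$ and let $D'_e$ be the disjoint union of the normalisations of its reduced components. We equip $H^1(D_e)$ with the cup product pairing $\psi_e$, and $H^1(D'_e)$ with the sum $\psi'_e$ of the cup product pairings of its components, weighted by their multiplicities in $\Phi_e$. Writing $r_e\colon H^1(S_e)\to H^1(D'_e)$ for the pullback, we have
\[ \int_{S_e}(\alpha\cup h_e^*\beta)\cup(\alpha'\cup h_e^*\beta')=-\psi'_e(r_e\alpha,r_e\alpha')\,\psi_e(\beta,\beta'). \]
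Consider the decomposable map
\[ u:=((r_e\otimes\mathrm{id})\circ v_e)_e\colon V\longrightarrow\bigoplus_e H^1(D'_e)\otimes H^1(D_e), \]
and give its target the form $\langle\ ,\ \rangle:=\bigoplus_e\psi'_e\otimes\psi_e$. For $x,y\in V$, we obtain
\begin{equation}\label{eq form}
\theta(x)\cdot\theta(y)=-\langle u(x),u(y)\rangle.
\end{equation}
By Lemma \ref{lemma Rosati} below, $u(V)$ is non-degenerate. The form pairs the Frobenius eigenvalue $\lambda$ only with $q^2/\lambda$, so $u(V^{\tr})$ is also non-degenerate. By \eqref{eq form}, it now suffices to show that $u(x)=0$ implies $\theta(x)=0$ for $x\in V^{\tr}$.

We claim that $\ker r_e=h_e^*H^1(D_e)$. Indeed, $\ker r_e$ is the pullback of $H^1(Q)$, where $Q$ is the cokernel of $\Alb(D'_e)\to\Alb(S_e)$. The morphism $S_e\to Q$ contracts every component of $\Phi_e$. All fibres of $h_e$ are connected and numerically equivalent, so this morphism contracts each of them and factors through $D_e$, which proves the claim. Consequently, if $u(x)=0$, then $\theta_e(x)$ lies in $h_e^*H^2(D_e)\subset\NS(S_e)$. For $x\in V^{\tr}$, it also lies in $T(S_e)$, and so it vanishes.
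\end{proof}

The lemma used above is a consequence of Weil's positivity theorem. It is stated in terms of non-degeneracy, since this is the property that survives extension of scalars to $\QQ_\ell$.

\begin{lemma}\label{lemma Rosati}
With the above notation, the image of any decomposable map
\[ u\colon V\longrightarrow\bigoplus_e H^1(D'_e)\otimes H^1(D_e) \]
is non-degenerate.
\end{lemma}

\begin{proof}
Let $A$ be the product of the Albanese varieties of all the varieties occurring in the source and target, with one factor for each occurrence. We equip $H:=H^1(A)$ with the orthogonal sum $\psi$ of the forms $\psi_e$ and $\psi'_e$ and of the forms given by polarisations of the remaining factors. Let $R\subset\End(H)$ be the $\QQ$-algebra spanned by the endomorphisms of $A$. Adjunction with respect to $\psi$ restricts to a Rosati involution $*$ on $R$, and so the form $\Tr_{R/\QQ}(xy^*)$ is positive definite \cite[\S 21]{Mumford}. The same is then true for $\Lambda:=R\otimes_\QQ R$.

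The algebra $\Lambda$ acts on $H\otimes H$, and its involution corresponds to adjunction for $\psi\otimes\psi$. The source and target of $u$ are orthogonal direct summands of $H\otimes H$, and the extension of $u$ by zero is induced by an element of $\Lambda$, which we also call $u$. Right multiplication by $u^*$ on $\Lambda$ is adjoint to right multiplication by $u$ for the positive definite trace form. Hence the left ideals $\Lambda u^*u\subset\Lambda u$ have the same dimension, and we can write $u=zu^*u$ with $z\in\Lambda$. If $u(x)$ is orthogonal to the image of $u$, then $u^*u(x)=0$, and thus $u(x)=0$.
\end{proof}

\subsection{The image of the restriction map}

Let $Z$ be a component of $\cG_{m,k}$ lying over $B$, and let $D(Z)\subset T(Z)$ be the image of $(H^1(Z)\otimes H^1(B))^{\tr}$ under the cup product. By Proposition \ref{prop positivity} for the single morphism $Z\to B$, this subspace is non-degenerate. We thus have an orthogonal decomposition into non-degenerate subspaces
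\[ T(Z)=D(Z)\oplus T'(Z). \]

\begin{thm}\label{thm nondegenerate}
For the model $\cX$ of Proposition \ref{prop model}, the subspace $\rho(T(Y^{(0)}))$ of $H^2(Y^{(1)})$ is non-degenerate.
\end{thm}

\begin{proof}
The morphism $Y_i\to B_i$ factors through both $p_1$ and $p_2$, so $p_m^*D(Z_{m,i})\subset c_i(V_i^{\tr})$. For $m\in\{1,2\}$ and a component $Z$ of $\cG_{m,k}$, let $I_{m,Z}$ be the set of indices $i$ with $Z_{m,i}=Z$. By Proposition \ref{prop component}, the space $\rho(T(Y^{(0)}))$ is the sum of the subspaces
\[ W_0:=\rho\Big(\bigoplus_i c_i(V_i^{\tr})\Big)\qquad\text{and}\qquad W_{m,Z}:=\rho\Big(\bigoplus_{i\in I_{m,Z}}p_m^*T'(Z)\Big). \]
We will show that these subspaces are non-degenerate and pairwise orthogonal. We denote the connected components of $Y^{(1)}$ by $S_e$.

Let us start with $W_0$. If $S_e\subset Y_i\cap Y_j$, then $Z_{m,i}\neq Z_{m,j}$ for at least one $m$. For this $m$, the map $p_m$ sends $S_e$ into a connected component $D_e$ of $Z_{m,i}\cap Z_{m,j}$, which is a smooth curve by Property (b) of \S\ref{sec curves}. Thus the pullbacks of both $H^1(Z_{m,i})$ and $H^1(Z_{m,j})$ to $S_e$ factor through $H^1(D_e)$. This shows that $\theta:=\rho\circ\bigoplus_i c_i$ has the form considered in Proposition \ref{prop positivity} with $V=\bigoplus_i V_i$, and so $W_0$ is non-degenerate.

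Next, let $J_{m,Z}$ be the set of indices $e$ with $p_m(S_e)=Z$. We have just seen that $p_1(S_e)$ and $p_2(S_e)$ cannot both be surfaces, so the sets $J_{m,Z}$ are pairwise disjoint. If $i\in I_{m,Z}$ and $S_e\subset Y_i$ with $e\notin J_{m,Z}$, then $S_e\to Z$ factors through a point or a smooth curve, and $T'(Z)$ pulls back to zero. Hence $W_{m,Z}$ is supported on the surfaces indexed by $J_{m,Z}$, and the spaces $W_{m,Z}$ are pairwise orthogonal.

For $e\in J_{m,Z}$, both components containing $S_e$ are indexed by elements of $I_{m,Z}$. We obtain a graph with vertices $I_{m,Z}$ and edges $J_{m,Z}$, whose coboundary map we denote by $\delta\colon\QQ^{I_{m,Z}}\to\QQ^{J_{m,Z}}$. Then there is an isometry
\[ W_{m,Z}\simeq T'(Z)\otimes_\QQ\mathrm{im}(\delta), \]
where $\QQ^{J_{m,Z}}$ carries the form $\sum_e\deg(S_e\to Z)\,x_e^2$. This form is positive definite, so $W_{m,Z}$ is non-degenerate.

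Finally, we check that $W_0$ is orthogonal to $W_{m,Z}$; by symmetry, we take $m=1$. Let $e\in J_{1,Z}$ with $S_e\subset Y_i\cap Y_j$, and let $B$ be the image of $Z$ in $\cC_k$. Then $Z_{2,i}$ and $Z_{2,j}$ are distinct and both lie over $B$. By Property (b), there is a section $\sigma\colon B\to Z_{2,i}\cap Z_{2,j}$ such that $p_2=\sigma\circ f_1\circ p_1$ on $S_e$. Therefore
\[ (p_1^*\alpha\cup p_2^*\beta)|_{S_e}=p_1^*(\alpha\cup f_1^*\sigma^*\beta) \]
for $\alpha\in H^1(Z)$ and $\beta$ in $H^1(Z_{2,i})$ or $H^1(Z_{2,j})$. The component of $W_0$ on $S_e$ is thus contained in $p_1^*D(Z)$, which is orthogonal to $p_1^*T'(Z)$ by the projection formula.
\end{proof}

\section{Proofs of the main results}\label{sec proofs}

In this section, we return to characteristic zero, and varieties are over $\Kb$ unless stated otherwise.

\subsection{Fibre products and genus one fibrations}

We begin with a standard observation.

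\begin{lemma}\label{lemma dominant}
Let $X'\dashrightarrow X$ be a dominant rational map of smooth projective threefolds. If $H^3(X')$ is pure, then so is $H^3(X)$.
\end{lemma}

\begin{proof}
Blowing up a point does not change $H^3$, and blowing up a smooth curve adds a Tate twist of its $H^1$. By resolving the indeterminacy, we can thus assume that the map is a morphism. It is generically finite, so $H^3(X)$ is a direct summand of $H^3(X')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm fibre product}]
By Lemma \ref{lemma dominant}, we can extend $F$ and replace $X$ with the generic fibre of the model $\cX$ of Proposition \ref{prop model}. This model satisfies the assumptions of Proposition \ref{prop criterion} by Proposition \ref{prop component} and Theorem \ref{thm nondegenerate}.
\end{proof}

\begin{cor}\label{cor genus one}
If a smooth projective threefold $X$ is dominated by a threefold fibred over a surface in curves of genus one, then $H^3(X)$ is pure.
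\end{cor}

\begin{proof}
Let $M$ be the function field of the base and let $j\in M$ be the $j$-invariant of the generic fibre $\Gamma$. Choose a subfield $F\subset M$ of transcendence degree one over $\Kb$ which contains $j$, and an elliptic curve $\Gamma_1$ over $F$ with invariant $j$. After a finite extension of $M$, we have $\Gamma\simeq\Gamma_{1,M}$. Replacing $F$ with its algebraic closure in $M$, we can write $M=F(\Gamma_2)$ for a smooth projective geometrically connected curve $\Gamma_2$, and after further finite extensions we can assume that $\Gamma_2$ has genus at least two. These data descend to a finite extension of $K$, so the result follows from Theorem \ref{thm fibre product} and Lemma \ref{lemma dominant}.
\end{proof}

\subsection{Fibrations in surfaces}

\begin{proof}[Proof of Theorem \ref{main thm}]
By Lemma \ref{lemma dominant}, we can assume that there is a morphism $g\colon X\to C$ onto a smooth projective curve whose geometric generic fibre $S$ is connected and not of general type. The field over which $S$ is defined is abstractly isomorphic to $\CC$. We claim that $S$ is either birational to an abelian surface or dominated by a surface with a genus one fibration. Indeed, a birationally ruled surface is dominated by the product of a curve and an elliptic curve, and Enriques, bielliptic and properly elliptic surfaces have genus one fibrations. K3 surfaces are covered by curves of geometric genus one by the theorem of Bogomolov and Mumford; see \cite{MM} and \cite[Chapter 13]{Huybrechts}. In the second case of the claim, we spread out over a finite cover of $C$ and apply Corollary \ref{cor genus one}.

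In the first case, we pass to a finite cover of $C$ and use equivariant resolution of singularities. We can then assume that $g$ is an abelian scheme over a dense affine open $U\subset C$ and that multiplication by $-1$ extends to an involution $\iota$ of $X$. We treat the two eigenspaces $H^3(X)^{\pm}$ of $\iota$ separately.

The quotient $X/\iota$ satisfies Poincar\'e duality with $\QQ_\ell$-coefficients, so $H^3(X)^+=H^3(X/\iota)$ is a direct summand of $H^3$ of a resolution of $X/\iota$. The geometric generic fibre of this resolution is birational to a Kummer K3 surface. Hence $H^3(X)^+$ is pure by the case already treated.

Over $U$, the involution acts on $R^ig_*\QQ_\ell$ by $(-1)^i$. If $L$ is an $\iota$-invariant ample class, then the Leray spectral sequence and hard Lefschetz on the fibres give
\[ H^3(X_U)^-=H^0(U,R^3g_*\QQ_\ell)=L\cup H^0(U,R^1g_*\QQ_\ell). \]
By the global invariant cycle theorem \cite[Th\'eor\`eme 4.1.1]{HodgeII}, this is the image of $L\cup H^1(X)^-$. By \cite[Corollaire 8.2.8]{HodgeIII}, the kernel of $H^3(X)\to H^3(X_U)$ is the Gysin image of $H^1(D)$, where $D$ is a resolution of $X\setminus X_U$. We obtain an algebraic correspondence inducing a surjection
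\[ H^1(X)\oplus H^1(D)\longrightarrow H^3(X)^-. \]
Its kernel comes from a rational sub-Hodge structure of weight one, and so corresponds to an abelian subvariety of $\Pic^0(X)\times\Pic^0(D)$. By Poincar\'e reducibility, after a finite extension of $K$, the representation $H^3(X)^-$ is a direct summand of a Tate twist of $H^1(X)\oplus H^1(D)$. It is therefore pure.
\end{proof}

\subsection{Classification and independence of $\ell$}

\begin{proof}[Proof of Corollary \ref{cor classification}]
We use the existence of minimal models and abundance for threefolds \cite{Mori,Kollar}. If $\kappa(X)=-\infty$, then $X$ is dominated by $\PP^1\times S$ for a surface $S$, and a pencil on $S$ shows that $X$ is swept out by ruled surfaces. If $\kappa(X)=1$, the general fibre of the Iitaka fibration is a surface of Kodaira dimension zero. If $\kappa(X)=2$, it is a curve of genus one, and a pencil on the base shows that $X$ is swept out by surfaces with genus one fibrations. The last two arguments also apply to the Stein factorisation of a morphism from a Calabi--Yau threefold onto a curve or a surface, by adjunction. Theorem \ref{main thm} covers all these cases.

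Suppose finally that $\kappa(X)=0$ and that a minimal model of $X$ is not a Calabi--Yau threefold. This model then has a finite cover with terminal singularities, torsion canonical class and positive irregularity. By \cite[Theorem 8.3]{Kawamata}, a further \'etale cover is a product with a non-zero abelian variety $A$. If $\dim A\leq 2$, then Theorem \ref{main thm} applies. If $\dim A=3$, then $H^3(A)=\bigwedge^3H^1(A)$ is pure, and we conclude by Lemma \ref{lemma dominant}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor independence}]
The threefold $X$ is not of general type, so it satisfies the Lefschetz standard conjecture by \cite{Tankeev}. In particular, its K\"unneth projectors are algebraic. By averaging over Galois conjugates, we can represent them by $\QQ$-cycles defined over $K$ which do not depend on $\ell$. By \cite[Theorem 0.1]{TSaito}, the alternating trace of the composition of an algebraic correspondence with an element of the Weil group of non-negative degree is rational and independent of $\ell\neq p$. Hence the semisimplification of the Weil group representation on $H^w(X_{\Kb},\QQ_\ell)$ is independent of $\ell$. A semisimple representation of the Weil group underlies at most one pure Weil--Deligne representation up to isomorphism \cite[Lemma 1.4]{TY}, which gives the result.
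\end{proof}

\end{document}
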